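# Query Order Need Not Matter, Even If the Polynomial Hierarchy Is Infinite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an oracle relative to which the polynomial hierarchy is infinite and yet $\mathrm P^{\mathrm{NP}}=\mathrm P^{\mathrm{NP}}_{\parallel}$, that is, $\Theta_2^p=\Delta_2^p$. Relative to this oracle, any polynomial number of sequential NP queries can be replaced by $n$ parallel queries, or by $\log n$ sequential ones. The constant in front of $\log n$ is optimal, since a collapse at $(1-\varepsilon)\log n$ queries collapses the polynomial hierarchy relative to every oracle. More generally, the set of levels of an infinite relativized polynomial hierarchy at which sequential and parallel access coincide can be prescribed arbitrarily.

## 1 Introduction

A doctor can order all tests at the first visit, or can wait for each result before choosing the next test. The second method looks more powerful. This paper asks whether that impression can be justified when the tests are NP queries.

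Hemaspaandra, Hempel, and Wechsung [HHW98] proved that, apart from explicitly listed exceptions, the order of two queries to the boolean hierarchy affects what can be computed, unless the polynomial hierarchy collapses. By counting mind changes they identified each of their classes with a constant number of parallel NP queries. Kadin's theorem [Kad88], later sharpened in [CK96, BCO93], then separates the classes.

Behind this result lies a more basic question: does it help to put NP queries in an order at all? In other words, is $\mathrm P^{\mathrm{NP}}$ larger than $\mathrm P^{\mathrm{NP}}_\parallel=\mathrm P^{\mathrm{NP}[O(\log n)]}$? One would like the same kind of answer, namely that it is larger unless the polynomial hierarchy collapses. Kadin's method does extend to slowly growing numbers of queries [Wag87, Cha01], but it stops short of $\log n$. To our knowledge, there has been neither a proof of the desired implication nor an oracle against it.

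We show that the implication fails relative to an oracle, and that it can be made to fail at any chosen levels. For every set $I$ of positive integers there is an oracle $A$ such that $\mathrm{PH}^A$ is infinite and

$$
\begin{cases}
\mathrm P^{\Sigma_k^A}=\mathrm P^{\Sigma_k^A}_{n\text{-tt}}=\mathrm P^{\Sigma_k^A[\log n]} & \text{if } k\in I,\\[3pt]
\mathrm P^{\Sigma_k^A}\neq \mathrm P^{\Sigma_k^A}_{\parallel} & \text{if } k\notin I.
\end{cases}
$$

Here $n$ is the input length, so the bounds $n$ and $\log n$ do not depend on the running time of the simulated machine. This locates the limit of Kadin's theorem. For rational $c>0$ and $f(n)=\lfloor c\log n\rfloor$, the implication

$$
\mathrm P^{\mathrm{NP}[f]}=\mathrm P^{\mathrm{NP}[f+1]}\ \Longrightarrow\ \mathrm{PH}\text{ collapses}
$$

holds relative to every oracle if and only if $c<1$.

The main step is a new bound on mind changes. A $\mathrm P^{\mathrm{NP}}$ computation can in general change its mind exponentially often. We show that if only a sparse random part of the oracle is withheld from it, then the mind changes caused by that part can be tracked by a counter of linear range. The changes are of two kinds. One kind is cheap to describe going forward in time, the other going backward, and every mixture of the two is cheap in at least one direction. From this bound we obtain a way to hide an arbitrary set one level up in the polynomial hierarchy while making sequential NP queries useless. Iterating the hiding infinitely often gives the oracle.

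The closest earlier oracles are those of Buhrman and Fortnow [BF99], where $\mathrm P^{\mathrm{NP}}=\mathrm P^{\mathrm{NP}[1]}$ and $\mathrm{NP}\ne\mathrm{coNP}$, and of Mahmoud [Mah26], where $\mathrm P^{\mathrm{NP}}=\mathrm{DP}$ and $\Sigma_2^p\neq\Pi_2^p$. In both, the boolean hierarchy collapses, and so the polynomial hierarchy must collapse too. Oracles separating sequential from parallel access are well known [BH91, SL94].

Several of our ingredients are borrowed. Combining coding with random restrictions goes back to Ko [Ko89], and coding in layers, with a further restriction for each layer, appears in [Imp11, HN21, Mah26]. Mahmoud also uses tables with one mark per row in which a row may be emptied. Lemma 3.4 adapts Håstad's switching lemma [Hås86] and uses Razborov's encoding proof [Raz95]. The hiding theorem and its iteration are modeled on Friedberg's jump inversion [Fri57] and on Harrington's infinite towers of jump inversions [Har76].

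## 2 Preliminaries

Strings are binary and logarithms are to base 2. We write $\chi_A$ for the characteristic function of $A$ and $\oplus$ for marked union. Tuples are coded in a standard polynomial-time way, with the code longer than each component.

We drop the superscript $p$ from relativized classes. Thus $\Sigma_1^A=\mathrm{NP}^A$ and $\Sigma_{k+1}^A=\mathrm{NP}^{\Sigma_k^A}$, and $\Pi_k^A$ consists of the complements of the sets in $\Sigma_k^A$. The hierarchy $\mathrm{PH}^A$ is *infinite* if $\Sigma_k^A\ne\Pi_k^A$ for all $k\geq 1$.

The classes $\mathrm P^{\mathcal C[f]}$, $\mathrm P^{\mathcal C}_{f\text{-tt}}$, and $\mathrm P^{\mathcal C}_\parallel$ allow, respectively, at most $f(n)$ sequential queries, at most $f(n)$ parallel queries, and polynomially many parallel queries to a set in $\mathcal C$. When $\mathcal C=\Sigma_k^A$, the deterministic machine may also query $A$ free of charge. Our collapses do not use this freedom, and our separations hold in spite of it.

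For a polynomially bounded, polynomial-time computable function $r$, let $\mathrm{BH}^A_r$ be the class of languages $L$ for which some function $\Phi$ from strings to natural numbers satisfies

$$\{\langle x,v\rangle \mid \Phi(x)\ge v\}\in \mathrm{NP}^A$$

and, for all but finitely many $x$,

$$\Phi(x)\le r(|x|)\qquad\text{and}\qquad x\in L\iff \Phi(x)\text{ is odd}.$$

One may think of $\Phi$ as a count of mind changes. For constant $r$ this is the $r$th level of the boolean hierarchy [CGH+88]; for growing $r$, see [Wag90]. The value $\Phi(x)$ can be found with $r$ parallel queries, or by binary search with $\lceil\log(r+1)\rceil$ sequential queries.

We use three standard facts, each valid for every oracle $A$.

**(P1)** If $Z\in\Sigma_2^A\cap\Pi_2^A$, then $\mathrm{NP}^Z\subseteq\Sigma_2^A$.

**(P2)** If $\mathrm{coNP}^A\subseteq \mathrm{NP}^A/\mathrm{poly}$, then $\mathrm{PH}^A=\Sigma_3^A$ [Yap83].

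**(P3)** Suppose a deterministic machine asks a fixed number of sequential queries. Among the answer sequences whose "yes" answers are all correct, the true sequence is the lexicographically largest (compare [Kre88]). Indeed, any larger sequence first departs from the true one by an incorrect "yes."

## 3 Doing without Query Order

In this section we construct an oracle relative to which the polynomial hierarchy is infinite and order is useless at every level. Section 4 treats arbitrary sets of levels.

We begin with the range in which a collapse does follow. The next lemma is essentially known [Kad88, Wag87, Cha01]. We include a proof because it shows what the oracle has to prevent.

**Lemma 3.1.** *Let $\varepsilon>0$, and let $f$ be a polynomial-time computable integer function with $1\le f(N)\le(1-\varepsilon)\log N$ for all large $N$. For every $A$, if $\mathrm P^{\mathrm{NP}^A[f]}=\mathrm P^{\mathrm{NP}^A[f+1]}$, then $\mathrm{PH}^A=\Sigma_3^A$.*

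**Proof.** We may assume $\varepsilon=1/c$ for an integer $c$. Let $Y\in\mathrm{NP}^A$. For large $n$, put $N=(2n)^c$, $h=2^{f(N)}$, and $r=2h-1$, so that $2hn\le N$. Let $L$ contain a string of length $N$ if an odd number of its first $r$ blocks of length $n$ belong to $Y$. Binary search decides $L$ with $f+1$ queries. Hence some machine decides $L$ with exactly $f$ queries.

On an input $X$ of length $N$, identify that machine's answer sequences with $0,\dots,h-1$. Let $o(a)$ be its output on sequence $a$, let $a^*$ be the true sequence, and put

$$\Phi(X)=o(0)+\big|\{a\mid 1\le a\le a^*,\ o(a)\ne o(a-1)\}\big|.$$

Then $\Phi(X)\le h$, and $\Phi(X)$ is odd exactly when $X\in L$. By (P3), "$\Phi(X)\geq v$" is an $\mathrm{NP}^A$ predicate. A *test* is the predicate on $n$-bit strings obtained from it by fixing $v$ and all of $X$ except one block.

Suppose $Y$ has both nonmembers and members of length $n$, the other case being trivial. Let $D_0$ and $D_1$ be any distributions on these two sets, respectively. Form $X_j$ by drawing $j$ blocks from $D_1$ and then $r-j$ blocks from $D_0$, independently, and padding with zeros. For $1\le j\le r$ and $1\le v\le h$, let

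$$d_{j,v}=\Pr[\Phi(X_j)\ge v]-\Pr[\Phi(X_{j-1})\ge v].$$

Since $\Phi(X_j)\equiv j\pmod 2$, we have $\sum_v(-1)^v d_{j,v}=\pm1$ for each $j$. Thus $\sum|d_{j,v}|\ge r\ge h+1$, whereas telescoping gives $\sum d_{j,v}\le h$. So some $d_{j,v}$ is at most $-1/(2rh)\le -1/N^2$. By averaging, some test accepts $D_0$ with probability at least $1/N^2$ greater than it accepts $D_1$.

By the minimax theorem, there is a single distribution on tests under which every nonmember is accepted with probability at least $1/N^2$ greater than every member. By Hoeffding's inequality, there are then $N^6$ tests and a threshold such that exactly the nonmembers pass at least the threshold number of tests. With these as advice, $\overline Y\in\mathrm{NP}^A/\mathrm{poly}$. Now apply (P2). ∎

This proof writes more hard instances into the input than the simulating machine has mind changes. At $\log n$ queries there is no room for that. A sequential machine might still *find* further hard instances by using the answers to earlier ones. Our oracle prevents this by placing the hard instances at rare random locations.

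We first analyze one layer of the construction. For $m\ge2$, a *cell of size $m$* is a triple $(y,b,u)$ with $|y|=m$, $b\in\{0,1\}$, and $|u|=3m^8$. There are at most $2^{4m^8}$ such cells. A *token* of a cell $\kappa$ of size $m$ is a pair $(\kappa,w)$ with $|w|=m^{14}$. A token has the size of its cell.

Fix an integer $i\ge40$, and let $t=2^i$. Let $\mathcal K$ be a set of cells whose sizes lie between $\sqrt i$ and $t$. A cell or token of size $m$ has *weight* $\omega=m^8/i^2$, and the weight of a set is the sum of the weights of its members. Write $K=2^{m^{14}}$ for the number of tokens of such a cell. Since $m^2\ge i$,

$$
\omega\ge i^2,\qquad K\ge 2^{i^5\omega},\qquad\text{and there are at most } 2^{4i^2\omega}\text{ cells of size }m. \tag{1}
$$

In the *basic experiment*, each cell of $\mathcal K$ receives a uniformly random *true token* and is declared *hidden* with probability $2^{-\omega}$. All choices are independent. Let $H$ be the set of true tokens of the hidden cells, and let $V$ be the set of true tokens of the other cells. The actual oracle will contain $V$ and some subset $H'$ of $H$. We need statements that hold for all $H'$ at once.

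A *term* is a consistent conjunction of at most $t$ literals whose variables are tokens of cells in $\mathcal K$. A set $S$ of tokens is viewed as the assignment that makes exactly its members true. A *decision list* $F$ is a finite sequence of terms ending with the empty term. We write $F(S)$ for the first entry of $F$ that $S$ satisfies. From here through Lemma 3.4, $F$ is fixed before the experiment is run.

Let $W\subsetneq W'$ be sets of tokens of hidden cells, with at most one token from each cell. These need not be true tokens. We call the passage from $W$ to $W'$

- a *blocking move* if $W'=W\cup\{a\}$ and $\neg a$ occurs in $F(V\cup W)$;
- an *advancing move* if every token of $W'-W$ occurs positively in $F(V\cup W')$.

A set is *reachable* if it is obtained from $\emptyset$ by zero or more moves. The hidden cells are exactly those that $V$ misses, so reachability depends on $\mathcal K$, $F$, and $V$ only. It does not depend on the true tokens of the hidden cells.

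**Fact 3.2.** *Let $H'\subseteq H$, and let $W$ be a reachable subset of $H'$ of maximum cardinality. Then $F(V\cup W)=F(V\cup H')$.*

**Proof.** Let $T$ be the earliest entry that is satisfied by some $S$ with $V\cup W\subseteq S\subseteq V\cup H'$. Obtain $W'$ by adding to $W$ the tokens outside $V$ that occur positively in $T$. Then $W'\subseteq H'$, and $V\cup W'$ satisfies $T$. By the choice of $T$, we have $T=F(V\cup W')$. If $W'\ne W$, this is an advancing move, contrary to maximality. So $T=F(V\cup W)$.

If $V\cup H'$ did not satisfy $T$, then $T$ would contain $\neg a$ for some $a\in H'-W$. Adding $a$ would be a blocking move, again contrary to maximality. So $V\cup H'$ satisfies $T$, and the choice of $T$ gives $T=F(V\cup H')$. ∎

The following bound on mind changes is the central step of the paper.

**Lemma 3.3.** *For every $\lambda>0$, the probability that $H$ has a reachable subset of cardinality at least $\lambda$ is at most $t^{-\lambda}$.*

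**Proof.** A *chain* is a sequence $\emptyset=W_0,W_1,\dots,W_\ell$ of moves, each labeled as blocking or advancing. List the tokens of $W_\ell$ in order of entry, breaking ties lexicographically. The *shape* of the chain records, for each token, its size and one of three roles: blocking, first in an advancing move, or later in an advancing move. There are at most $(3t)^d$ shapes with $d$ tokens.

Fix a shape with $d$ tokens. It determines the total weight $\alpha$ of the advancing tokens and the total weight $\beta$ of the blocking tokens. Let $\mu(S)=\Pr[V=S]$. Given $V$, the true tokens of the hidden cells are uniform and independent. So the expected number of chains of this shape with $W_\ell\subseteq H$ is

$$E=\sum_{(V,\ \text{chain})}\mu(V)\prod_{a\in W_\ell}K_a^{-1},$$

where $K_a$ is the number of tokens of the cell of $a$. We bound $E$ in two ways.

*Forward count.* Fix $V$ and choose the moves from first to last. A blocking token must occur in a term that is already determined, so it has at most $t$ possible values. By (1) it contributes a factor of at most $t\,2^{-i^5\omega}$. An advancing token has at most $2^{4i^2\omega}K$ possible values, so it contributes at most $2^{4i^2\omega}$. Since $\mu$ sums to 1,

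$$E\le t^d\,2^{4i^2\alpha-i^5\beta}. \tag{2}$$

*Backward count.* A cell contributes the factor $2^{-\omega}$ to $\mu(S)$ if $S$ misses it, and the factor $(1-2^{-\omega})/K\ge 1/(2K)$ if $S$ contains one of its tokens. Therefore

$$\mu(V)\prod_{a\in W_\ell}K_a^{-1}\le 2^{d-\alpha-\beta}\,\mu(V\cup W_\ell).$$

Fix $S=V\cup W_\ell$ and undo the moves from last to first. Suppose $V\cup W_j$ is known. If move $j$ is advancing, its tokens occur in $F(V\cup W_j)$, so each has at most $t$ possible values. If it is blocking, its token is determined by its cell, so it has at most $2^{4i^2\omega}$ possible values. Undoing all moves recovers both $V$ and the chain. Summing over $S$ gives

$$E\le (2t)^d\,2^{4i^2\beta-\alpha}. \tag{3}$$

If $8i^2\beta\le\alpha$, then

$$4i^2\beta-\alpha\le-\alpha/2\le-(\alpha+\beta)/4.$$

Otherwise, since $i\ge 40$,

$$4i^2\alpha-i^5\beta\le(32-i)i^4\beta\le-(8i^2+1)\beta\le-(\alpha+\beta).$$

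So one of (2) and (3) gives $E\le(2t)^d2^{-(\alpha+\beta)/4}$. Since $\alpha+\beta\ge i^2d\ge40id$, we get $E\le(2t)^dt^{-10d}$. Summing over shapes, the probability in question is at most $\sum_{d\ge\lambda}(6t^{-8})^d\le t^{-\lambda}$. ∎

To control the higher levels of the hierarchy we also need a switching lemma.

**Lemma 3.4.** *For every $\lambda>0$, with probability at least $1-2^{-\lambda/2}$, the function $H'\mapsto F(V\cup H')$ on subsets of $H$ has a decision tree in which the tokens queried along each path have total weight less than $\lambda$.*

**Proof.** Represent $(V,H)$ by the restriction $\rho$ that maps $V$ to $1$, $H$ to $*$, and all other tokens of cells in $\mathcal K$ to $0$. We assign a mass $\nu$ to every restriction that has at most one nonzero token per cell. The mass is the product, over the cells, of the following factors:

- $(1-2^{-\omega})/K$ if the cell has a token set to $1$;
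- $2^{-\omega}/K$ if it has a token set to $*$;
- $1/K$ if all its tokens are set to $0$.

On outcomes of the experiment, $\nu$ equals probability. The total mass is

$$\prod_{\text{cells}}(1+1/K)\le\exp\Big(\sum_{m\ge2}2^{4m^8-m^{14}}\Big)\le2.$$

Changing a star of weight $\omega$ to either $0$ or $1$ multiplies the mass by at least $2^{\omega-1}$.

Consider the following tree. In round $j$, it takes the first entry $T_j$ that is not falsified by $\rho$ and the answers received so far. It then queries the set $Q_j$ of all variables of $T_j$ that are still unset. If there are none, it outputs $T_j$. This tree computes the required function.

Call $\rho$ *bad* if the tree has a path of weight at least $\lambda$. For each bad $\rho$ choose such a path, and let $d\geq 1$ be its number of queries. Obtain $\rho^*$ from $\rho$ by setting the variables of each $Q_j$ so as to agree with $T_j$. For each query, record its position in $T_j$, its answer on the path, and whether it ends its round. There are at most $(4t)^d$ records of length $d$.

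The restriction $\rho^*$ and the record determine $\rho$. Indeed, $T_1$ is the first entry not falsified by $\rho^*$, and the record then identifies $Q_1$. After we overwrite $Q_1$ with the recorded answers, the first entry not falsified is $T_2$, and so on. Restoring stars on all the $Q_j$ gives $\rho$.

The weight of the path is at least $\max(\lambda,i^2d)\ge\lambda/2+20id$. Hence $\nu(\rho)\le2^{d}\,2^{-\lambda/2}\,t^{-20d}\,\nu(\rho^*)$, and

$$\Pr[\rho\text{ is bad}]\le 2\cdot2^{-\lambda/2}\sum_{d\ge1}(8t^{-19})^d\le2^{-\lambda/2}.\qquad ∎$$

We now assemble the layers. It is essential in the next theorem that $B^*$ does not depend on $Z$.

**Theorem 3.5.** *For every set $B$ there are a set $B^*$ and a map $\Lambda$ from sets to sets such that the following hold for every $Z$, with $A=\Lambda(Z)$.*

- **(a)** *For every string $z$, the value $\chi_A(z)$ depends on $Z$ only through the strings shorter than $z$.*
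- **(b)** *$B\in\mathrm P^A$ and $Z\in\Sigma_2^A\cap\Pi_2^A$.*
- **(c)** *$\mathrm{NP}^A\subseteq\mathrm P^{B^*\oplus Z}$.*
- **(d)** *$\mathrm{NP}^A\ne\mathrm{coNP}^A$.*
- **(e)** *$\mathrm P^{\mathrm{NP}^A}=\mathrm{BH}^A_{n/4}$.*

**Proof.** We define $\Lambda$ by random choices and show that almost every outcome works.

*The oracle.* Independently, give every cell a uniformly random true token and a random *rank*. The rank of a cell of size $m$ lies in $\{1,\dots,m^2,\infty\}$ and satisfies

$$\Pr[\text{rank}>i\mid\text{rank}\ge i]=2^{-m^8/i^2}\qquad(1\le i\le m^2).$$

Since $\sum 1/i^2<2$, rank $\infty$ has probability at least $2^{-2m^8}$.

Let $\mathrm{Tok}(Z)$ contain the true token of every cell, except for the cells $(y,b,u)$ of rank $\infty$ with $b=\chi_Z(y)$. Call these exceptional cells *empty*. Put

$$\mathrm{Pad}(Z)=\{\langle y,0^{2^{|y|^2}}\rangle\mid y\in Z\},\qquad \Lambda(Z)=B\oplus\mathrm{Tok}(Z)\oplus\mathrm{Pad}(Z)\oplus G.$$

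The table $G=\bigcup_{i\ge40}G_i$ will be defined in stages, without reference to $Z$. Every string in $G_i$ will be longer than $2^i$.

*Stage $i$.* Call a string $y$, and also each cell $(y,b,u)$, *old* if $|y|^2<i$. The number $s_i$ of old strings is at most $2^{\sqrt i+1}$. A cell is *live* if it is not old, has size at most $2^i$, and has rank at least $i$. Let $V_i$ be the set of true tokens of the live cells of rank $i$, and let $H_i$ be the set of true tokens of the other live cells.

The *history* of stage $i$ lists the cells of size at most $2^i$ that are not live, with their ranks and true tokens. Conditioned on the history, $(V_i,H_i)$ is distributed as in the basic experiment on the live cells.

We will define $G_i$ from $B$, the history of stage $i$, and $V_i$. For $j<i$, the history of stage $i$ determines the history of stage $j$ and $V_j$, and hence $G_j$.

Let $\sigma\in\{0,1\}^{s_i}$ list the values of $\chi_Z$ on the old strings. Then $B$, the history, and $\sigma$ determine $\Lambda(Z)$ on all strings of length at most $2^i$, apart from the tokens of live cells. For any $\sigma$ and any set $S$ of tokens of live cells, let $A_\sigma[S]$ be the oracle on these lengths obtained by declaring exactly the tokens in $S$ to be present in the live cells. When $\sigma$ agrees with $Z$,

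$$\Lambda(Z)\text{ agrees with }A_\sigma\big[V_i\cup(H_i\cap\mathrm{Tok}(Z))\big]\text{ on all lengths up to }2^i. \tag{4}$$

*Computations as decision lists.* Enumerate the clocked $\mathrm P^{\mathrm{NP}}$ oracle machines $M_e$. Each consists of a deterministic machine and a nondeterministic oracle machine that answers its queries. Only the latter accesses the oracle. We may assume that the number of queries depends only on the input length $n$. Let the polynomial $q_e(n)\ge n$ bound the total length of a deterministic computation together with one nondeterministic path per query, whatever the answers and the oracle. The *stage of $(e,n)$* is $i=\max(40,\lceil\log q_e(n)\rceil)$. For fixed $e$, we have $2^i=n^{O(1)}$ and $s_i=n^{o(1)}$.

For $|x|=n$ and $\sigma\in\{0,1\}^{s_i}$, define a decision list $F_{e,x,\sigma}$ as follows. Consider each answer sequence for $M_e(x)$, together with each choice of one accepting nondeterministic path, including its oracle answers, for every query answered "yes." Keep the choice if these oracle answers are mutually consistent and agree with $A_\sigma[\emptyset]$ outside the tokens of live cells. The answers on tokens of live cells then form a term. Label it with the answer sequence and the resulting output.

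Sort the entries by decreasing answer sequence, breaking ties in a fixed way. The all-"no" sequence supplies the final, empty term. By (P3),

$$F_{e,x,\sigma}(S)\text{ is labeled with the true answer sequence of }M_e(x)\text{ relative to }A_\sigma[S]. \tag{5}$$

These lists depend only on $B$ and the history of stage $i$, so Lemmas 3.3 and 3.4 apply to them.

*The table.* Let $G_i$ consist of all tuples

$$\langle0^{2^i},e,x,\sigma,W,c\rangle$$

such that $i$ is the stage of $(e,|x|)$, the set $W$ is reachable for $F_{e,x,\sigma}$ and $V_i$, and $c\in\{0,1\}$ is the output labeling $F_{e,x,\sigma}(V_i\cup W)$. This definition uses only $B$, the history, and $V_i$, as promised.

*Fixing the random choices.* With probability 1, the following three statements hold. In the last two, $i$ is the stage of $(e,n)$.

1. For all sufficiently long $y$ and both values of $b$, some cell $(y,b,u)$ has rank $\infty$.
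2. For every $e$, all large $n$, all $x\in\{0,1\}^n$, and all $\sigma$, every subset of $H_i$ that is reachable for $F_{e,x,\sigma}$ has fewer than $n/10$ elements.
3. For every $e$, all large $n$, all $x\in\{0,1\}^n$, and all $\sigma$, the function $H'\mapsto F_{e,x,\sigma}(V_i\cup H')$ on subsets of $H_i$ has a decision tree of depth less than $n$.

Statement 1 fails at length $m$ with probability at most $2^{m+1}\exp(-2^{m^8})$. By Lemma 3.3, statement 2 fails at $(e,n)$ with probability at most $2^{n+s_i-in/10}\le2^{s_i-3n}$. By Lemma 3.4 with $\lambda=6n$, and because all weights exceed 6, statement 3 fails at $(e,n)$ with probability at most $2^{s_i-2n}$. For each $e$ these bounds are summable, so the Borel–Cantelli lemma applies.

Fix an outcome that satisfies all three statements. None of them mentions $Z$. Now let $Z$ be arbitrary and let $A=\Lambda(Z)$. The algorithms below handle finitely many exceptional inputs by table lookup.

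*Proof of (a) and (b).* Only tokens and padded copies depend on $Z$. Each depends on the membership of a single shorter string $y$, which proves (a). Clearly $B\in\mathrm P^A$. By statement 1, for long $y$,

$$\chi_Z(y)=b\iff(\exists u)(\forall w)\,[((y,b,u),w)\notin\mathrm{Tok}(Z)],$$

where $|u|=3|y|^8$ and $|w|=|y|^{14}$. So $Z$ and its complement are both in $\Sigma_2^A$.

*Proof of (c).* A token of $H_i$ either lies in $\mathrm{Tok}(Z)$ for every $Z$, or its presence is determined by one value $\chi_Z(y)$ with $|y|\le2^i$. So each tree from statement 3 can be rewritten as a tree of depth less than $n$ that queries $Z$ and outputs a bit. The rewritten trees do not depend on $Z$.

Let $B^*$ encode, bit by bit, the query or output at each node of each such tree. A node is addressed by $e$, $x$, $\sigma$, and the answers leading to it. A polynomial-time machine with oracle $B^*\oplus Z$ can read $\sigma$ from $Z$ and walk down the tree. By (4) and (5), it obtains the output of $M_e(x)$ relative to $A$. Every set in $\mathrm{NP}^A$ is decided by some $M_e$, so (c) follows.

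*Proof of (d).* Suppose $\mathrm{NP}^A=\mathrm{coNP}^A$. Then emptiness of a cell is an $\mathrm{NP}^A$ predicate. Hence some $M_e$ behaves as follows relative to $A$, on input $0^n$ with $n$ large. For each of the first $n$ strings $y$ of length $n$, it finds an empty cell $(y,b,u)$ by prefix search. It then asks, for each of these $n$ cells, whether the oracle contains a token of that cell.

These cells have size $n$ and rank $\infty$, so for large $n$ they are live at the stage $i$ of $(e,n)$. Their true tokens lie in $H_i-H'$, where $H'=H_i\cap\mathrm{Tok}(Z)$. Adding any one of these tokens to $H'$ changes the true answer sequence. Otherwise the machine would find the same cells and would again be told, now incorrectly, that none of them has a token.

By (4) and (5), the tree from statement 3 must therefore query all $n$ of these tokens on input $H'$. But its depth is less than $n$, a contradiction.

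*Proof of (e).* Let $M_e$ decide $L$ relative to $A$. For a long input $x$ of length $n$, let $i$ be the stage of $(e,n)$, let $\sigma$ agree with $Z$, and put

$$\Phi(x)=\max\big\{\,2|W|+c\ \big|\ W\subseteq\mathrm{Tok}(Z)\text{ and }\langle0^{2^i},e,x,\sigma,W,c\rangle\in G\,\big\}.$$

The sets $W$ that occur here are exactly the reachable subsets of $H'=H_i\cap\mathrm{Tok}(Z)$. By statement 2, $\Phi(x)\le n/5+1\le n/4$.

The maximum is attained at a set $W$ of largest cardinality. By Fact 3.2, (4), and (5), the corresponding bit $c$ is $\chi_L(x)$. Thus $x\in L$ exactly when $\Phi(x)$ is odd.

Finally, "$\Phi(x)\ge v$" is an $\mathrm{NP}^A$ predicate. The machine reads $\sigma$ from $\mathrm{Pad}(Z)$, which takes polynomial time because $2^{|y|^2}<2^i$ for old $y$. It guesses $c$ and a set $W$ of fewer than $n/10$ tokens, each of length at most $2^i$. It then checks the two membership conditions and that $2|W|+c\ge v$. So $L\in\mathrm{BH}^A_{n/4}$. The reverse inclusion holds for every oracle. ∎

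We can now prove the main theorem of this section.

**Theorem 3.6.** *There is an oracle $A$ such that $\mathrm{PH}^A$ is infinite and, for every $k\ge1$,*

$$\mathrm P^{\Sigma_k^A}=\mathrm P^{\Sigma_k^A}_{n\text{-tt}}=\mathrm P^{\Sigma_k^A[\log n]}.$$

**Proof.** Let $B_1=\emptyset$. For each $k$, apply Theorem 3.5 to $B_k$ to obtain a map $\Lambda_k$ and the set $B_{k+1}=B_k^*$.

There are sets $A_1,A_2,\dots$ such that

$$A_k=\Lambda_k(A_{k+1})\qquad\text{for all }k.$$

Indeed, by (a), these equations define all the $A_k$ at a given length from their values at shorter lengths. So the sets can be constructed simultaneously by induction on length. Put $A=A_1$.

By (b) for $\Lambda_{k+1}$, we have $B_k^*\in\mathrm P^{A_{k+1}}$. Then (c) for $\Lambda_k$ gives

$$\mathrm{NP}^{A_k}\subseteq\mathrm P^{A_{k+1}}, \tag{6}$$

and so $\Sigma_2^{A_k}\subseteq\mathrm{NP}^{A_{k+1}}$. The reverse inclusion follows from (b) for $\Lambda_k$ and (P1). Thus $\Sigma_2^{A_k}=\mathrm{NP}^{A_{k+1}}$, and induction on $k$ yields

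$$\Sigma_k^A=\mathrm{NP}^{A_k}. \tag{7}$$

By (d), none of these classes is closed under complement, so $\mathrm{PH}^A$ is infinite.

By (e), $\mathrm P^{\Sigma_k^A}=\mathrm{BH}^{A_k}_{n/4}$. For large $n$, a language in this class is decided by at most $n/4$ parallel queries, or by at most $\lceil\log(n/4+1)\rceil\le\log n$ sequential queries, to a set in $\mathrm{NP}^{A_k}=\Sigma_k^A$. No other oracle access is needed. ∎

**Corollary 3.7.**

1. *Let $c>0$ be rational and let $f(n)=\lfloor c\log n\rfloor$. The implication "if $\mathrm P^{\mathrm{NP}[f]}=\mathrm P^{\mathrm{NP}[f+1]}$, then $\mathrm{PH}$ collapses" holds relative to every oracle if and only if $c<1$.*
2. *Relative to some oracle, $\mathrm{PH}$ is infinite and every function in $\mathrm{FP}^{\mathrm{NP}}$ is computable with one round of parallel $\mathrm{NP}$ queries. In particular, lexicographically largest witnesses for every $\mathrm{NP}$ relation can be found in this way.*

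**Proof.** Part 1 combines Lemma 3.1 with Theorem 3.6. For part 2, apply Theorem 3.6 to the language that gives the length and the bits of the function value, and ask the queries for all positions together. ∎

## 4 General Case

Theorem 3.6 treats all levels alike. Is that forced? For example, if order is useless for NP, must it be useless for $\Sigma_2^p$, or conversely? We show that no relativizing argument links the levels in either direction. For this we need a companion to Theorem 3.5 in which order matters, whichever set is hidden.

**Theorem 4.1.** *Theorem 3.5 remains true when (e) is replaced by*

- **(e′)** $\mathrm P^{\mathrm{NP}^A}_\parallel\ne\mathrm P^{\mathrm{NP}^A}$.

**Proof.** For each $n\ge1$ choose $j_n\in\{0,1\}^n$, and for each $u\in\{0,1\}^n$ choose $r_u\in\{0,1\}^{3n}$. Make all choices uniformly and independently. Using the lexicographic order, put

$$R=\{ur_u\mid u\le j_{|u|}\}.$$

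Carry out the construction of Theorem 3.5 with $B\oplus R$ in place of $B$ and with $G=\emptyset$. The proofs of (a)–(d) did not use the particular contents of $G$. So with probability 1, these four properties hold for all $Z$.

Let $N$ be a clocked nondeterministic oracle machine whose accepting paths on input $\langle0^n,c\rangle$ output $n$-bit strings. Say that $N$ *isolates $j$ with $c$* if it has an accepting path on this input and every accepting path outputs $j$.

**Claim.** *With probability 1, the following holds for every $N$, every polynomial $q$ with natural coefficients, and all large $n$. There are no $Z$ and no $c\le q(n)$ such that $N$ isolates $j_n$ with $c$ relative to $\Lambda(Z)$.*

To prove the claim, fix $N$ and $q$. On input $0^n$, let $M_e$ ask, for every $c\le q(n)$, every position, and every bit, whether some accepting path of $N(\langle0^n,c\rangle)$ outputs that bit in that position. Its answer sequence determines which string, if any, is isolated with each $c$. Let $i$ be the stage of $(e,n)$.

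By Lemma 3.4, except with probability $2^{s_i-\sqrt n/2}$, every list $F_{e,0^n,\sigma}$ has a tree whose paths all have weight less than $\sqrt n$. Suppose this holds, and suppose $N$ isolates $j_n$ with $c$ relative to some $\Lambda(Z)$. Let $\sigma$ agree with $Z$. Follow the tree on input $H_i\cap\mathrm{Tok}(Z)$, and let $W$ be the set of queried tokens that are present. The input $W$ follows the same path. By (4) and (5), $N$ also isolates $j_n$ with $c$ relative to $A_\sigma[V_i\cup W]$.

Call $(\sigma,W,c)$ a *hint* if $W\subseteq H_i$ has weight less than $\sqrt n$ and $c\le q(n)$. There are few hints. Writing $\omega(W)$ for the weight of $W$, we have

$$\sum_{W\subseteq H_i}2^{-5i^2\omega(W)}\le\exp\Big(\sum_{m\ge2}2^{4m^8-5m^8}\Big)\le2.$$

So the number of hints is at most $2^{s_i}\cdot2^{5i^2\sqrt n+1}\cdot(q(n)+1)$, which is at most $2^{n/2}$ for large $n$.

We now bound the unconditional probability that some hint lets $N$ isolate $j_n$. Fix all random choices except $j_n$ and the $r_u$ with $|u|=n$. This fixes the set of hints. For a hint $\eta=(\sigma,W,c)$ and $j\in\{0,1\}^n$, let $O_{\eta,j}$ be the oracle $A_\sigma[V_i\cup W]$ that results from setting $j_n=j$. Say that $\eta$ *works for $j$* if $N$ isolates $j$ with $c$ relative to $O_{\eta,j}$.

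Because $G=\emptyset$, the oracle $O_{\eta,j}$ is independent of the $r_u$ with $u>j$. Consider the first accepting path of $N(\langle0^n,c\rangle)$ relative to it, if there is one. This path queries some $ur_u$ with $|u|=n$ and $u>j$ with probability at most $2^{i-3n}$. Hence, except with probability $2^{i-3n/2}$, this happens for no pair $(\eta,j)$.

In that case each hint works for at most one string. For if $\eta$ works for $j$ and $j'>j$, then the first accepting path relative to $O_{\eta,j}$ is still an accepting path relative to $O_{\eta,j'}$, and it outputs $j\ne j'$. So at most $2^{n/2}$ strings have a working hint. Since $j_n$ is uniform and independent of the $r_u$, it is one of them with probability at most $2^{-n/2}$.

Altogether, the assertion fails at $n$ with probability at most

$$2^{s_i-\sqrt n/2}+2^{i-3n/2}+2^{-n/2}.$$

This is summable in $n$, and there are countably many pairs $(N,q)$. The claim follows from the Borel–Cantelli lemma.

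Fix an outcome satisfying the claim and (a)–(d), and let $A=\Lambda(Z)$ for any $Z$. Binary search finds $j_n$, so

$$L=\{\langle0^n,l\rangle\mid\text{the $l$th bit of $j_n$ is }1\}$$

is in $\mathrm P^{\mathrm{NP}^A}$. Suppose $L\in\mathrm P^{\mathrm{NP}^A}_\parallel$. Collect the queries asked for $l=1,\dots,n$, and let the polynomial $q(n)$ bound their number. Let $N(\langle0^n,c\rangle)$ guess exactly $c$ of these queries and verify that each has answer "yes." It then outputs the $n$ bits obtained by answering "yes" to those queries and "no" to the rest. When $c$ is the true number of "yes" answers, $N$ isolates $j_n$. This contradicts the claim and proves (e′). ∎

**Theorem 4.2.** *For every set $I$ of positive integers there is an oracle $A$ such that $\mathrm{PH}^A$ is infinite and, for every $k\ge1$,*

$$
\begin{cases}
\mathrm P^{\Sigma_k^A}=\mathrm P^{\Sigma_k^A}_{n\text{-tt}}=\mathrm P^{\Sigma_k^A[\log n]} & \text{if } k\in I,\\[3pt]
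\mathrm P^{\Sigma_k^A}\neq \mathrm P^{\Sigma_k^A}_{\parallel} & \text{if } k\notin I.
\end{cases}
$$

**Proof.** Repeat the proof of Theorem 3.6, taking $\Lambda_k$ and $B_k^*$ from Theorem 3.5 if $k\in I$ and from Theorem 4.1 otherwise. Statements (6) and (7), and the infinitude of $\mathrm{PH}^A$, used only (a)–(d). For $k\in I$, the equalities follow from (e) as before.

For $k\notin I$, note that (6) gives $A\in\mathrm P^{A_k}$, so free queries to $A$ can be simulated by free queries to $A_k$. By (7) and (e′),

$$\mathrm P^{\Sigma_k^A}_\parallel\subseteq\mathrm P^{\mathrm{NP}^{A_k}}_\parallel\subsetneq\mathrm P^{\mathrm{NP}^{A_k}}=\mathrm P^{\Sigma_k^A}.\qquad ∎$$

These results do not decide whether $\mathrm P^{\mathrm{NP}}=\mathrm P^{\mathrm{NP}}_\parallel$ collapses the unrelativized polynomial hierarchy. They show that a proof of that implication must use a nonrelativizing technique, so the mind change and easy-hard arguments that settle the case of constantly many queries cannot suffice.
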